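# Removing all periodic points: a complete obstruction from the K-theory of endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when a self-map of a closed smooth manifold of dimension at least 3 is homotopic to a map with no periodic points at all. The complete obstruction is a bounded trace of the class of the map in the K-theory of endomorphisms. For simply connected manifolds it is the Lefschetz zeta function. In general it is strictly stronger than the Nielsen numbers of all iterates, and than the class in topological restriction homology. We also prove the Malkiewich–Ponto conjecture on periodic points in families, over finite base complexes.

## 1. Introduction

Klein and Malkiewich [KM] lifted Milnor's identity between torsion and the Lefschetz zeta function to the K-theory of endomorphisms. A self-map $f$ of a finite complex has a class $[f]$ in this K-theory. Its image in topological restriction homology (TR) records the Reidemeister traces of all iterates of $f$ [CLMPZ]. The authors of [CLMPZ] suggest that $[f]$ itself might capture deeper dynamical information. We show that it does: it decides whether all periodic points can be removed.

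### Previous results

* **Finitely many periods.** In dimension at least 3, $f$ is homotopic to a map $g$ with $\mathrm{Fix}(g^n)=\emptyset$ if and only if the Nielsen numbers $N(f^k)$ vanish for all $k\mid n$ (Jezierski [J1, J2]). The map $g$ depends on $n$. Malkiewich and Ponto [MP] identified this condition with the vanishing of the $n$th Fuller trace, answering conjectures of Klein and Williams [KW2].
* **All periods.** Special cases were known. Aperiodic flows handle the homotopy class of the identity when $\chi=0$ [Wil, Ku]. On tori (Halpern) and nilmanifolds (Keppelmann), $f$ is homotopic to a map with finitely many periodic points exactly when $N(f^n)$ is bounded [Ke]. The condition that all Lefschetz numbers $L(f^n)$ vanish has been widely studied as a necessary condition [GKNS, Ma].
* **Families.** Malkiewich and Ponto conjectured that the fibrewise Fuller trace is a complete obstruction when the fibre has dimension at least $\dim B+3$. The case $n=1$ is in [KW1]. The conjecture is listed as open in [W].

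### New results

Let $M$ be a closed connected Riemannian manifold and $f\colon M\to M$ a continuous map. An *$n$-chain* consists of points $x_i\in M$, for $i\in\mathbb Z/n$, and homotopy classes of paths from $f(x_i)$ to $x_{i+1}$. For $0<R\le\infty$, let $C_n^R(f)$ be the space of $n$-chains in which each class contains a path of length $<R$. Its projection to $M^n$ is a local homeomorphism.

Constant paths embed $\mathrm{Fix}(f^n)$ in $C_n^R(f)$. The components of $C_n^R(f)$ divide $\mathrm{Fix}(f^n)$ into open and closed sets, the *$R$-classes*. The $\infty$-classes are the Nielsen classes. Call $f$ **$R$-null** if every $R$-class has fixed point index zero, for every $n$.

Let $\pi=\pi_1M$, and let $\varphi$ be the endomorphism of $\pi$ induced by $f$. In §6 we define a homomorphism $\mathrm{tr}^b$, the *bounded trace*, on the reduced K-group $\widetilde K_0(\mathbb Z\pi;\varphi)$ of $\varphi$-semilinear endomorphisms.

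**Theorem A.** *If $\dim M\ge3$, the following are equivalent.*

1. *$f$ is homotopic to a continuous map with no periodic points.*
2. *$f$ is $R$-null for some finite $R$.*
3. *$\mathrm{tr}^b[f]=0$.*

**Corollary B.** *Let $\dim M\geq 3$.*

* (a) *If $[f]=0$ in $\widetilde K_0(\mathbb Z\pi;\varphi)$, then (1) holds.*
* (b) *Suppose that $\pi$ is virtually abelian, or that $\pi$ is a CAT(0) group and $\varphi$ is inner. Then (1) holds if and only if $N(f^n)=0$ for all $n$.*
* (c) *If $M$ is simply connected, then (1) holds if and only if the Lefschetz zeta function of $f$ is $1$. Equivalently, by Milnor's identity, the endomorphism torsion of [KM] is $\tau(t)=t^{\chi(M)}\in\mathbb Q(t)^\times$.*

Some hypothesis on $\pi$ is needed in (b).

**Theorem C.** *In each dimension $m\ge7$ there is a self-map $f$ of a closed manifold such that $N(f^n)=0$ for all $n$, but every map homotopic to $f$ has a periodic point. The class of $f$ in $\pi_0\mathrm{TR}$ is zero.*

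**Theorem D.** *Let $E\to B$ be a smooth bundle of closed $m$-manifolds over a finite complex, with $m\ge\dim B+3$. A fibrewise map $f\colon E\to E$ is fibrewise homotopic to a map $g$ with $\mathrm{Fix}(g^n)=\emptyset$ if and only if its $n$th fibrewise Fuller trace vanishes.*

This is the Malkiewich–Ponto conjecture in the conjectured range of dimensions. They also allow infinite finite-dimensional bases, which we do not treat. We make no smoothness claim for the map in Theorem A(1).

### Method

We repeat three operations and pass to a limit.

* *Cancellation* (§3) removes one period, with control on the homotopy. It works in families and gives Theorem D.
* *Thinning* (§4) reroutes the paths that join long orbits, for all periods at once, through a compact relation with no short cycles.
* *Squeezing* (§5) produces a map near that relation which is $\delta$-null for arbitrarily small $\delta$.

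The cancellation argument is in the spirit of [HQ] and [J1]. Squeezing uses the idea behind monotone maps of manifolds of dimension at least 3 [Wa]. A metric refinement of Nielsen classes for fixed points appears in [Br].

## 2. General position

In §§2–3, $B$ is a finite simplicial complex of dimension $d$, and $E\to B$ is a smooth bundle with closed fibres of dimension $m\ge d+3$. Maps, paths, homotopies and products are fibrewise. From §4 on, $B$ is a point.

*Tame* means semialgebraic. We use the standard results on dimension, triangulation, piecewise triviality, extension and approximation [BCR]. We may assume that $E\subset B\times\mathbb R^q$ is tame, has tame fibrewise charts, and has a tame neighbourhood retraction $r$ that is a submersion on each fibre. To arrange this, extend the bundle over a closed manifold retracting to $B$, replace its projection by a Nash submersion of Nash manifolds, and pull back along a tame approximation to the inclusion of $B$.

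The *segment* between nearby points $x,y$ is the path $r((1-t)x+ty)$. A compact tame set over $B$ is *thin* if its fibres have dimension at most 1.

**Lemma 2.1.** *Let $X_0\subset X$ be compact tame sets and $u\colon X\to E$ a tame map. Let $Z$ be a tame set parametrizing tuples $(x_i,y_i)_{i=1}^k$, with $y_i\in E$ and with distinct $x_i\in X\setminus X_0$. After an arbitrarily small tame perturbation of $u$ rel $X_0$, the subset of $Z$ on which $u(x_i)=y_i$ for all $i$ has dimension at most $\dim Z-km$.*

*Finitely many sets $Z$ can be treated at once. The same holds with $\mathbb R^\nu$ and $\nu$ in place of $E$ and $m$.*

*Proof.* Take a tame function $\rho$ with zero set $X_0$. Put $u_p=r(u+\rho p)$, where $p$ is a small $\mathbb R^q$-valued polynomial of degree at most $k$. By interpolation, each point of $Z$ imposes a condition of codimension $km$ on $p$. Project the set of solutions to the space of polynomials and take a generic fibre. ∎

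Fix an integer $N$. Call $f\colon E\to E$ *generic* if it is tame and finite-to-one, and $\mathrm{Fix}(f^k)$ has finite fibres over $B$ for $k\le N$. A map $x\colon W\to E$ is *wandering off $W_0\subset W$* if
$$f^kx(w)\ne f^lx(w')$$
whenever $w\notin W_0$, $(k,w)\ne(l,w')$, $0\le k,l\le2N$ and $|k-l|\le N$.

**Lemma 2.2.**

* (a) *Generic maps are dense. A tame map that is finite-to-one on a closed tame set can be made finite-to-one by a small perturbation rel that set.*
* (b) *Let $f$ be generic, $W$ thin and $W_0\subset W$ closed and tame. Any tame $x\colon W\to E$ can be made wandering off $W_0$ by a small perturbation rel $W_0$.*

*Proof.* (a) By Lemma 2.1, we can arrange that the $k$-tuples of distinct points with a common image form a set of dimension at most $d+m$. Likewise, the $k$-tuples of distinct orbits of a given period in a common fibre form a set of dimension at most $d$. An infinite tame set has dimension at least 1, so taking $k>d+m$ proves the assertions.

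(b) Apply Lemma 2.1 in three cases.

* If $w=w'$, the forbidden pairs $(w,x(w))$ form a set of dimension at most $d+1<m$.
* If $w'\in W_0$, the forbidden triples $(w,w',x(w))$ form a set of dimension at most $d+2<m$.
* Otherwise, the forbidden tuples $(w,w',x(w),x(w'))$ form a set of dimension at most $d+2+m<2m$. ∎

A *relation* is a subset $K\subset E\times_BE$. Its elements are *steps* $x\to y$. A *$k$-cycle* is a sequence $(x_i)_{i\in\mathbb Z/k}$ with each $x_i\to x_{i+1}$ a step. We often use the following compactness principle: if $K$ is compact and all its $k$-cycles lie in a given open set, the same is true of some neighbourhood of $K$.

A *fin* for $f$ consists of a thin set $A$, a tame map $\alpha\colon A\to E$, and a tame homotopy $\gamma\colon A\times I\to E$ from $f\alpha$ to a finite-to-one map $\omega$. Its relation is compact and has three kinds of steps:

* *$f$-steps* $x\to f(x)$;
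* *end steps* $\alpha(a)\to\omega(a)$;
* *interior steps* $\alpha(a)\to\gamma(a,t)$, for $0<t<1$.

**Lemma 2.3.** *Let $f$ be generic and $A_0\subset A$ closed and tame. After a small perturbation of $\gamma$ rel $A_0\times I\cup A\times\partial I$, every cycle of length at most $N$ that uses no interior step with $a\in A_0$ uses no interior step at all.*

*Proof.* In a shortest counterexample the interior steps have distinct sources, since otherwise we could split the cycle. Let their parameters be $(a_i,t_i)$ and their targets $y_i$, for $i\in\mathbb Z/k$. Each $y_i$ reaches $\alpha(a_{i+1})$ by at most $N$ steps of the other two kinds. As $f$ and $\omega$ are finite-to-one, $a_{i+1}$ determines $y_i$ up to finitely many choices. So the possible tuples $(a_i,t_i,y_i)_i$ form a tame set of dimension at most $d+2k<km$, independent of the perturbation. Apply Lemma 2.1. ∎

If $\alpha$ is injective, we can *push $f$ along the fin*. Extend $\gamma$ to a tame homotopy $\bar\gamma$ of $f$, and put
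$$f_s(x)=\bar\gamma(x,s\chi(x)).$$
Here $\chi\colon E\to I$ is tame, equals 1 at the points $\alpha(a)$ with nonconstant paths, and is supported close to those points. Then $f_s\alpha=\gamma(-,s)$. If the support is small enough, all the graphs lie in a prescribed neighbourhood of the relation of the fin.

## 3. Cancelling one period

### 3.1. Framed sets

A *framed set* over $B$ is a compact set $Z=\psi^{-1}(0)$, where $\psi$ maps an open subset of $B\times\mathbb R^\nu$ to $\mathbb R^\nu$. We remember the germ of $\psi$ along $Z$, up to stabilization. A *labelling* in $V$ is a map $Z\to V$ over $B$. A *cobordism* is a labelled framed set over $B\times I$.

For the spaces $V$ used below, labels extend to neighbourhoods. The Pontryagin–Thom collapse then identifies cobordism classes with stable fibrewise maps $B\times S^0\to V_+$. An isolated compact set of fixed points is a framed set, and its class is its fibrewise index [D].

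We also use the local form of this correspondence. Suppose an open part of $Z$ is labelled by a proper map $\lambda$ to an open set $Y^\circ\subset B\times\mathbb R^m$. Replace $\psi(v)$ there by the sheared stabilization $(\psi(v),y-\lambda(v))$, so that the label becomes the coordinate $y$. Collapsing in the $v$-direction identifies this part with a map
$$Y^\circ\to QS^m=\operatorname{colim}_\nu\Omega^\nu S^{m+\nu}.$$
Missing a closed subset of $Y^\circ$ corresponds to sending it to the base point. Cobordisms correspond to homotopies. The zero set of $u\colon Y^\circ\to\mathbb R^m$ corresponds to $\kappa u$, where $\kappa\colon\mathbb R^m\to S^m\subset QS^m$ collapses the complement of a small ball.

Let $\Gamma$ be an open relation containing the graph of $f$. Let $\Lambda_n(f,\Gamma)$ be the space of tuples $(x_i,\gamma_i)_{i\in\mathbb Z/n}$, where $\gamma_i$ is a path from $f(x_i)$ to $x_{i+1}$ with $(x_i,\gamma_i(t))\in\Gamma$ for all $t$. The cyclic group $C_n$ acts by rotation. A homotopy of $f$ with graphs in $\Gamma$ *transports* such tuples, by prefixing each $\gamma_i$ with the reversed track of $x_i$.

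Suppose no proper divisor of $n$ is a period of $f$. Then $C_n$ acts freely on $P=\mathrm{Fix}(f^n)$, which is the fixed set of the Fuller map $(x_i)\mapsto(f(x_{i-1}))$. Passing to the quotient near $P$ makes $P/C_n$ a framed set. Constant paths label it in the homotopy orbit space $\Lambda_n(f,\Gamma)_{hC_n}$. Call this labelled framed set $z(f)$. A labelling in this space amounts to a $C_n$-cover with an equivariant map to $\Lambda_n(f,\Gamma)$.

**Proposition 3.1 (cancellation).** *Let $S$ be a finite set of positive integers closed under divisors. Let $n\notin S$ have all its proper divisors in $S$. Call a map admissible if its graph lies in $\Gamma$ and it has no periodic points with period in $S$.*

*If $f$ is admissible and $z(f)$ is null-cobordant, then $f$ is homotopic through admissible maps to a map $f'$ with $\mathrm{Fix}(f'^n)=\emptyset$.*

### 3.2. An interpolation lemma

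The next lemma lets us deform an iterate by changing only one of its factors.

Let $D\subset\mathbb R^m$ be the open unit ball. Let $X_0\subset X$ be compact tame sets with $\dim X\le2m-3$. Let $Y\subset X\times\bar D$ be compact and tame, with finite fibres over $X$. Call $u\colon Y\to\mathbb R^m$ *outward* if $\langle u(x,y),y\rangle>0$ whenever $|y|=1$. Call it *good* if it is outward and nowhere zero. For $s\colon X\to D$, the map $u_s(x,y)=y-s(x)$ is outward.

**Lemma 3.2.** *Suppose $u$ is good and equals $u_{s_0}$ over $X_0$, for some $s_0\colon X_0\to D$. Then $s_0$ extends to $s\colon X\to D$ such that $u$ is homotopic to $u_s$ through good maps, rel the part over $X_0$.*

*Proof.* Over a single point $x$, the assignment $s\mapsto u_s$ is a map
$$D\setminus Y_x\longrightarrow\prod_{y\in Y_x\cap D}(\mathbb R^m\setminus0)\times\prod_{y\in Y_x\cap\partial D}\{v:\langle v,y\rangle>0\}.$$
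Up to homotopy this is the inclusion of a wedge of $(m-1)$-spheres in their product. It is therefore $(2m-3)$-connected.

Triangulate $(X,X_0)$ so that, over each open simplex, $Y$ is a disjoint union of graphs, each in $D$ or in $\partial D$. Suppose $u=u_s$ over a subcomplex. Extend $s$ to a neighbourhood. By compactness, $u_s$ is uniformly close to $u$ over a smaller neighbourhood. So linear interpolation arranges $u=u_s$ over a neighbourhood of the subcomplex.

On the next simplex it remains to treat a closed disc in its interior, rel boundary. Over that disc the displayed maps form a map of fibre bundles, and the connectivity gives the required deformation. Extend the deformation to $Y$ by homotopy extension, first on $Y\cap(X\times\partial D)$ and then on the rest. ∎

### 3.3. Proof of Proposition 3.1

Take $N=\max(S\cup\{n\})$. Small perturbations preserve admissibility. Whenever we move the points $x_i$ of a label slightly, we move the ends of its paths with them.

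**Preparation.** Make $f$ generic. Let $Z=\psi^{-1}(0)$ be a null-cobordism, with time coordinate $t\in I$. It equals $z(f)$ at $t=0$ and is empty at $t=1$. Extend the labels to a neighbourhood, and make $\psi$ and the labels tame, rel $t=0$.

Apply Lemma 2.1 to $(d+2)$-tuples of distinct zeros over a common point of $B\times I$. This makes $Z$ finite over $B\times I$, hence thin over $B$. By Lemma 2.2(b) we can make $x_0$ injective on the $C_n$-cover of $Z$. Every label then has distinct points $x_i$.

A *box* is a fibre product $\mathcal U=U_0\times_B\dots\times_BU_{n-1}$ of pairwise disjoint tame chart domains. By compactness, the labels of $Z$ lie over finitely many boxes and their rotations. By induction on the number of boxes, it suffices to prove the following.

> Let $\mathcal U$ be a box, and let $\mathcal V$ be a tame invariant open set of tuples of distinct points. If $z(f)$ is null-cobordant over $C_n\mathcal U\cup\mathcal V$, then $f$ is admissibly homotopic to a map $f'$ with $z(f')$ null-cobordant over $\mathcal V$.

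Indeed, when $\mathcal V$ is empty the conclusion says that $\mathrm{Fix}(f'^n)=\emptyset$. We repeat the preparation before each application.

**Step 1: cut the cobordism.** Choose a tame $\mu\colon Z\to I$ that is supported over $C_n\mathcal U$ and equals 1 at all points not over $\mathcal V$. Extend $\mu$ to a neighbourhood, and extend $\psi$ constantly beyond the ends of $I$.

Regard $t$ as an extra fibre coordinate. The equations $\psi=0$, $t=s\mu$, for $s\in I$, define a cobordism from $z(f)$ to a framed set $z'$. The equations $\psi=0$, $t=\mu+s$ define a null-cobordism of $z'$. It lies over $\mathcal V$, because its points have $\mu\le t<1$.

Put $W=\operatorname{supp}\mu\cap\{t\le\mu\}\subset Z$ and $W_0=W\cap\{t=0\}$. The labels of the first cobordism factor through $P/C_n\cup_{W_0}W$, and that cobordism is a product away from $W$. The labels on $W$ have unique representatives $(x_i(w),\gamma_i(w))$ over $\mathcal U$. We may deform them rel $W_0$, provided the $x_i$ move only slightly. Then $z'$ remains null-cobordant over $\mathcal V$.

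**Step 2: make $\gamma_1,\dots,\gamma_{n-1}$ constant.** The labels on $W_0$ are true orbits. A small deformation therefore makes these paths constant on a closed tame neighbourhood $W_1$ of $W_0$ in $W$. On $W_1$ we then have $x_i=f^{i-1}x_1$ for $1\le i\le n$.

Keeping these equations, make $x_1|W_1$ wandering off $W_0$, and extend the perturbation over $W$. Next make the map $x\colon W\times\mathbb Z/n\to E$ wandering off $W_1\times\mathbb Z/n$. Now $x$ is injective, and no $x_i(w)$ with $w\notin W_0$ is periodic of period at most $N$.

Apply Lemma 2.3 to the fin given by $\gamma_1,\dots,\gamma_{n-1}$, with
$$A=W\times\{1,\dots,n-1\},\qquad A_0=W_1\times\{1,\dots,n-1\}.$$
Steps over $A_0$ are $f$-steps. Suppose a cycle of length at most $N$ has an end step $x_i(w)\to x_{i+1}(w)$ with $w\notin W_1$. By the wandering property, the next such end step follows immediately and has the same $w$. Continuing, we reach $x_0(w)$, where no end step starts. This is a contradiction.

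So all cycles of length at most $N$ are orbits of $f$. They miss the compact set $C=\alpha(\overline{A\setminus A_0})$. Push $f$ along the fin, with support near $C$ and outside $U_0$. By the compactness principle, the periodic orbits of period at most $N$ do not change, and neither does $f$ near them. A further perturbation near $C$, rel $\alpha(A)$, makes the new map finite-to-one and hence generic. Call it $f$ again.

For $i\neq0$, the transported path on $W$ is $\gamma_i^{-1}\gamma_i$. Contract it.

**Step 3: push the last path.** Put
$$g=f^{n-1},\qquad O=\{y\in U_1:f^{i-1}y\in U_i\text{ for }1\le i\le n\},$$
where $U_n=U_0$. A label on $W$ is now a point $y(w)=x_1(w)\in O$ together with a path $\gamma=\gamma_0$ from $f^ny(w)$ to $y(w)$.

Make $y$ wandering off $W_0$, keeping $x_i=f^{i-1}y$. Then $\alpha=gy$ is injective. Apply Lemma 2.3 to the fin $(W,\alpha,\gamma)$ with $A_0=W_0$, and let $K$ be its relation.

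By the wandering property, a cycle of $K$ of length at most $N$ either is an orbit of $f$, or runs repeatedly through $y(w),fy(w),\dots,f^{n-1}y(w)$ for a single $w$. The set $S$ contains no multiple of $n$. Hence:

* $K$ has no cycles with length in $S$.
* An $n$-cycle with $x_0=\alpha(w)$ lies in $\mathcal U$ and has $x_1=y(w)$.
* If $\gamma(w,t)=y(w)$, then $t=1$ or $w\in W_0$.

The last assertion follows from the wandering property for $t=0$, and from Lemma 2.3 for $0<t<1$.

Extend $y\alpha^{-1}$ to a tame map $c$ near $\alpha(W)$. Let $D_x$ be the open ball of radius $\theta$ about $c(x)$ in the chart on $U_1$. By compactness we can choose an open relation $\Gamma'$ with $K\subset\Gamma'\subset\Gamma$, a compact tame neighbourhood $X_1\subset U_0$ of $\alpha(W)$, and $\theta>0$, such that:

* $\Gamma'$ has no cycles with length in $S$;
* every $n$-cycle of $\Gamma'$ with $x_0\in X_1$ lies in $\mathcal U$;
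* $\bar D_x\subset O$ and $\{x\}\times\bar D_x\subset\Gamma'$ for $x\in X_1$.

Push $f$ along the fin within $\Gamma'$, obtaining $f_s$, with $\operatorname{supp}\chi\subset\operatorname{int}X_1$. If the support is small enough, then:

$(*)$ Whenever $x\in\operatorname{supp}\chi$ and $f_s^n(x)=x$, all the points $f_{s'}(x)$ with $s'\ge s$ lie within $\theta/4$ of $c(x)$.

To see this, shrink the support and take a limit of counterexamples. The limit is an $n$-cycle of $K$ beginning $\alpha(w)\to\gamma(w,t)$, with $\gamma(w,-)$ not constantly $y(w)$ on $[t,1]$. This contradicts the properties of $K$ listed above.

Define
$$X=\{x\in X_1:f_1(x)\in U_1,\ |f_1(x)-c(x)|\le\theta/2\},$$
$$Y=\{y\in O:gy\in X,\ y\in\bar D_{gy}\}.$$
These sets are compact and tame, and $g\colon Y\to X$ is finite-to-one. Let $Y^\circ$ be the set where $gy\in\operatorname{int}X$ and $y\in D_{gy}$. It is open in $B\times\mathbb R^m$. A point $y\in Y$ determines a label for $f_1$: take $x_i=f^{i-1}y$, take $\gamma_0$ straight in $D_{gy}$, and take the other paths constant.

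Consider any map $f'$ that agrees with $f_1$ off $\operatorname{int}X$ and has $f'(x)\in D_x$ on $X$. It is linearly homotopic to $f_1$ within $\Gamma'$. Its orbits of period $n$ through $X$ lie in $\mathcal U$, so they correspond bijectively to the zeros of
$$u_{f'}\colon Y\to\mathbb R^m,\qquad u_{f'}(y)=y-f'(gy).$$

The framings also correspond. In charts, the framing of $z(f')$ is given by the functions $x_{i+1}-f'(x_i)$. Those with $i\ne0$ do not depend on $f'$, and together with $y=x_1$ they form a triangular coordinate system. This identifies the framing with a stabilization of $u_{f'}$, in the same way for all $f'$.

Now follow the push backwards, and then follow the cobordism of Step 1. This gives a cobordism from $z(f_1)$ to $z'$. Transport all its labels to $f_1$. On $W$ the remaining path becomes $\gamma^{-1}\gamma$, which we contract. On orbits meeting $\operatorname{supp}\chi$, the transported path lies in $D_x$ by $(*)$, and we straighten it. The cobordism is now a product outside a compact part labelled in $Y^\circ$.

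**Step 4: realize the cobordism.** Let $Y''\subset Y$ be the closed tame set of points whose labels are not over $\mathcal V$. Write $u=u_{f_1}$. By §3.1, our cobordism gives a homotopy of $\kappa u\colon Y\to QS^m$, rel $Y\setminus Y^\circ$, to a map $h$ with $h(Y'')=*$.

Over $Y''$ this is a map to the homotopy fibre $QS^{m-1}$ of $\kappa$. By Freudenthal's theorem, the inclusion of $\kappa^{-1}(*)\simeq S^{m-1}$ in that fibre is $(2m-3)$-connected. Since
$$\dim Y\le m+d\le2m-3,$$
we can compress the map into $\kappa^{-1}(*)$, rel $Y''\setminus Y^\circ$.

Extending the deformation over $Y$ gives a map $u'\colon Y\to\mathbb R^m$. It agrees with $u$ on $Y\setminus Y^\circ$ and has no zeros on $Y''$. Moreover $\kappa u'$ is homotopic to $h$ rel $Y\setminus Y^\circ$, through maps sending $Y''$ to $*$. Thus replacing the zeros of $u$ by those of $u'$ turns $z(f_1)$ into a framed set cobordant to $z'$ over $\mathcal V$.

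Apply Lemma 3.2 to $u'|Y''$, with $X_0=X\setminus\operatorname{int}X$ and with each $D_x$ rescaled to $D$. We obtain a map $f'$ of the kind considered in Step 3, and a homotopy of good maps on $Y''$ from $u'$ to $u_{f'}$. Extend this homotopy over $Y$, keeping it outward, fixed over $X_0$, and equal to $u'$ and $u_{f'}$ at its ends. This is possible because these conditions are convex.

The zero set of the extended homotopy is a cobordism missing $Y''$. So $z(f')$ is cobordant to $z'$ over $\mathcal V$, and hence null-cobordant there. ∎

### 3.4. Proof of Theorem D

Up to homotopy equivalence, we may take $B$ simplicial. Put $\Lambda_k=\Lambda_k(f,E\times_BE)$. The $k$th Fuller trace is the $C_k$-equivariant stable fibrewise map $B\times S^0\to(\Lambda_k)_+$ obtained by Pontryagin–Thom collapse from the fixed set of the Fuller map. It is homotopy invariant, and it vanishes when that set is empty. If the $n$th trace vanishes, so does the $k$th for each $k\mid n$, by restriction to fixed points [MP, Theorems 1.1 and 1.4].

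Remove the divisors $k$ of $n$ in increasing order. When we reach $k$, the group $C_k$ acts freely on $\mathrm{Fix}(f^k)$. So the $k$th trace is the image of $z(f)$ under the fibrewise transfer
$$\Sigma^\infty_+(\Lambda_k)_{hC_k}\longrightarrow(\Sigma^\infty_+\Lambda_k)^{C_k},$$
which takes a framed set to its $C_k$-cover. This map is the inclusion of the free summand in the natural tom Dieck splitting [LMS, Ch. V]. It is therefore injective on homotopy classes of sections over $B$. Thus $z(f)$ is null-cobordant. Proposition 3.1 removes period $k$ without recreating the earlier ones. ∎

### 3.5. A single map

From now on $E=M$ and $m\ge3$. Put
$$\Gamma_R(f)=\{(x,y):\operatorname{dist}(fx,y)<R\}.$$
Call $R$ *small* if $10R$ is less than the convexity radius of $M$. For small $R$, the space $C_n^R(f)$ is the space of $n$-cycles of $\Gamma_R(f)$.

**Corollary 3.3.** *Let $R$ be small or $\infty$. Suppose $f$ is $R$-null and has no periods $<n$. Then $f$ is homotopic within $\Gamma_R(f)$ to a map with no periods $\le n$.*

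*Proof.* The spaces $\Lambda_n(f,\Gamma_R(f))$ and $C_n^R(f)$ have the same components. Over a point, the cobordism group containing $z(f)$ is free abelian on the $C_n$-orbits of these components. Each coefficient of $z(f)$, multiplied by $n$, is a sum of indices of $R$-classes. So it is zero, and Proposition 3.1 applies. ∎

## 4. Thinning

A *path system* for $f$ is a compact set $\mathcal K$ of pairs $(x,\gamma)$, with $\gamma$ a path starting at $f(x)$, that contains all pairs with $\gamma$ constant. Put
$$|\mathcal K|=\{(x,\gamma(t)):(x,\gamma)\in\mathcal K,\ t\in I\},$$
$$Z_n(\mathcal K)=\{(x_i,\gamma_i)_{i\in\mathbb Z/n}\in\mathcal K^n:\gamma_i(1)=x_{i+1}\}.$$
The space $Z_n(\mathcal K)$ contains $\mathrm{Fix}(f^n)$.

**Proposition 4.1.** *Let $j\ge1$ and $R<\infty$. Suppose $f$ is generic, with $N=j+1$, and has no periods $\le j$. There is a path system $\mathcal K$ such that:*

* (i) *$|\mathcal K|$ has no cycles of length at most $j$;*
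* (ii) *for every $n$, any two points in the same $R$-class are joined by a path in $Z_n(\mathcal K)$;*
* (iii) *if $R$ is small, then $|\mathcal K|\subset\Gamma_{2R}(f)$.*

*Proof.* We move each orbit onto a fine graph and then move it along that graph. Colouring the graph prevents short cycles.

Choose a small $\eta<R/3$ such that $\Gamma_\eta(f)$ has no cycles of length at most $j$. Choose $\epsilon>0$ so that sets of diameter at most $100\epsilon$, and their images under $f$, have diameter $<\eta/100$. We also require segments between points at distance at most $100\epsilon$ to exist and to have length at most twice that distance.

*Colours.* Take the colours $0,\dots,2j$, with arrows $c\to c+1$ for $c<2j$, and $c\to0$ for $c\ge j$. The simple closed walks have lengths $j+1,\dots,2j+1$. So a closed walk of length $n$ exists exactly when $n>j$. Fix one, $(c_i)_{i\in\mathbb Z/n}$, for each $n>j$.

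*The graph.* Take a finite $\epsilon$-dense set of vertices in $M$. Join every ordered pair at distance at most $10\epsilon$, including equal pairs, by a directed edge mapped to the segment. Let $H$ be the disjoint union of one copy of this graph for each colour.

By Lemma 2.2(b), perturb $H\to M$ by less than $\epsilon/10$ to be wandering off $\emptyset$. Identify $H$ with its image, and put
$$F=\bigcup_{i=0}^jf^{-i}(H).$$
This is a compact tame set of dimension at most 1, and $f(H)\cap F=\emptyset$. Hence no orbit has $j+2$ consecutive points in $F$. By compactness the same holds for the closed $\rho$-neighbourhood $F_\rho$, for some $0<\rho<\epsilon$.

We build $\mathcal K$ from the constant paths and three further compact sets.

**First move: into a finite set.** Choose a finite set $V\subset M$ with $f^i(V)\cap F=\emptyset$ for $0\le i\le j+2$. Take it so dense that each point of $M$ is joined to $V$ by a path whose images under these iterates have diameter $<\rho/10$.

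Cut a periodic orbit into blocks, starting a new block at each point outside $F_\rho$. Each block has at most $j+2$ points. Slide the first point of every block to $V$ along such a path, and let the other points follow as its iterates.

Within a block, use constant paths. Between blocks, use segments. These segments have length at most $\rho$ and stay at distance at least $\rho/2$ from $F$. Let $\mathcal K_1$ consist of all pairs $(x,\gamma)$ in which $\gamma$ is a segment from $f(x)$ with these two properties.

The orbit has now moved to a tuple $(x_i',\beta_i)$. The $x'_i$ lie in the finite set $V'=\bigcup_{i\le j+1}f^i(V)$. Both $V'$ and $f(V')$ miss $F$.

**Second move: onto the graph.** For each $v\in V'$ and colour $c$, choose a tame path $p_{v,c}$ of diameter $<3\epsilon$ from $v$ to a vertex of $H$ of colour $c$. Choose it to miss $f^{-1}(F)$, and to meet $F$ only at its end. This is possible because these sets have codimension at least 2.

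Slide all the $x_i'$ simultaneously along the paths $p_i=p_{x_i',c_i}$. At time $t$ use the connecting paths
$$(fp_i|_{[0,t]})^{-1}\cdot\beta_i\cdot p_{i+1}|_{[0,t]},$$
with the three parts parametrized in the proportions $t:1:t$. These paths miss $F$, except at their terminal points when $t=1$.

As the orbit and its period vary, only finitely many one-parameter families of pairs occur. Let $\mathcal K_2$ be their union. Call the finitely many pairs occurring at $t=1$ *entry pairs*. All steps of $\mathcal K_1$ and $\mathcal K_2$ lie in $\Gamma_\eta(f)$.

**Third move: along the graph.** We define a fin on a finite graph $A$. Each vertex of $A$ is a triple $(u,\beta,u')$. Here $u,u'$ are vertices of $H$, there is an arrow from the colour of $u$ to that of $u'$, and $\beta$ is a tame path from $f(u)$ to $u'$ meeting $F$ only at its end.

Include the entry pairs as vertices. For each such $u,u'$, also include one triple for each homotopy class containing a path of length $<R+\eta$, with $\beta$ close to that path. There are finitely many of these classes.

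Suppose that $(u,\beta,u')$ and $(u_1,\beta_1,u_1')$ are vertices, and that $e\colon u\to u_1$ and $e'\colon u'\to u_1'$ are edges of $H$ with
$$f(e)\cdot\beta_1\simeq\beta\cdot e'.$$
Then add an edge to $A$ between these vertices. Along it, let $\alpha$ traverse $e$, let $\omega$ traverse $e'$, and let $\gamma$ be a tame homotopy filling the square. The map $\omega$ is finite-to-one.

If $R$ is small, choose the filling inside the convex ball of radius $R+2\eta$ about $f(u)$. Then all its steps lie in $\Gamma_{2R}(f)$.

Apply Lemma 2.3 with $A_0$ the vertex set, and put $\mathcal K_3=\{(\alpha(a),\gamma(a,-)):a\in A\}$. This completes the construction of $\mathcal K$, and (iii) holds.

**Proof of (ii).** Take a path in $C_n^R(f)$ between two orbits. Necessarily $n>j$. Subdivide it so that each $x_i$ moves less than $\epsilon$ on each interval. At each subdivision time, replace $x_i$ by a vertex of colour $c_i$ within $4\epsilon$. At the two ends, use the vertices reached by the first two moves.

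Carry the homotopy classes along these short displacements. The new classes contain paths of length $<R+\eta$, so they give vertices of $A$. At the two ends they are the classes of the entry pairs, and we use those vertices. Consecutive vertices are joined by edges of $A$, because all the comparisons take place in convex balls. Traversing these edges simultaneously for all $i$ gives a path in $Z_n(\mathcal K)$. Together with the first two moves, it joins the two orbits.

**Proof of (i).** Consider a cycle of $|\mathcal K|$ of length at most $j$. It must meet $H$, since otherwise all its steps lie in $\Gamma_\eta(f)$.

A step that lands in $F$ is an $f$-step or a step of $\mathcal K_3$. Indeed, no step of $\mathcal K_1$ lands there, and the only steps of $\mathcal K_2$ that do are end steps of entry pairs. So the predecessor of a point of $f^{-i}(H)$, for $i<j$, lies in $f^{-i-1}(H)$ or in $H$. Going backwards from $H$, we find that the whole cycle lies in $F$ and is a cycle of the fin.

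Interior steps over vertices of $A$ miss $F$. By Lemma 2.3, the cycle therefore consists of $f$-steps and end steps. End steps begin and end in $H$, and $f^k(H)\cap H=\emptyset$ for $1\le k\le j$. So the two kinds cannot both occur. A cycle of $f$-steps is excluded by hypothesis. A cycle of end steps gives a closed walk of colours of length at most $j$, which is impossible. ∎

## 5. Squeezing and the limit

**Proposition 5.1.** *Suppose $f$ is $R$-null and $\mathcal K$ is a path system satisfying 4.1(ii). For every small $\delta>0$ there is a $\delta$-null map $g\simeq f$ whose graph lies in the $\delta$-neighbourhood of $|\mathcal K|$.*

*Proof.* Choose a very dense finite subset of $\mathcal K$. Join nearby members by short arcs in the space of all pairs $(x,\gamma)$ with $\gamma(0)=f(x)$. This gives a family of such pairs parametrized by a finite graph $G$. Since $m\ge3$, we can perturb the family so that its first coordinate is a PL embedding $G\subset M$. Write $\gamma_y$ for the path at $y\in G$.

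Let $L=M\cup_{G\times0}(G\times I)$. Define $a,b\colon L\to M$ by
$$(a,b)(x)=(x,f(x)),\qquad(a,b)(y,t)=(y,\gamma_y(t)).$$
If the choices are fine enough, two things hold. First, $(a,b)(L)$ lies within $\delta/10$ of $|\mathcal K|$. Second, let $(x_s,\gamma_s)$ be any path in $\mathcal K$ between two constant pairs. Then there is a path $y_s$ in $L$ from $x_0$ to $x_1$ with $(a,b)(y_s)$ within $\delta/10$ of $(x_s,\gamma_s(1))$ for all $s$. To construct it, go from $x_0$ to a vertex of $G$ whose pair is close to the initial one, go up to $G\times1$, follow edges there, and descend in the same way at the end.

Put
$$\mathcal Z_n=\{(y_i)\in L^n:\operatorname{dist}(by_i,ay_{i+1})<\delta/2\text{ for all }i\in\mathbb Z/n\}.$$
This is open in a polyhedron, so its components are open. By 4.1(ii) and the second property above, each $R$-class lies in one component. So $f^n$ has total index zero on the orbits in each component.

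Choose a thin regular neighbourhood $T$ of $G$ in $M$. It is the mapping cylinder of a map $p\colon\partial T\to G$. Over an interior point of an edge, the fibre of $p$ is $S^{m-2}$. Over a vertex, it is homotopy equivalent to $S^{m-1}$ minus a finite set. Since $m\ge3$, all these fibres are connected.

Use cylinder coordinates $(z,t)$ on $T$, with $t=1$ on $G$. Extend them to $T\cup(G\times I)$ by letting $(z,t)$ denote $(p(z),t-1)$ for $1\le t\le2$. Define $q_s\colon M\to L$ to be the identity outside $T$, and
$$q_s(z,t)=(z,(1+s)t)\quad\text{on }T.$$
Then $q_0$ is the inclusion, and $q_1$ is a surjection with connected fibres. If $T$ is thin enough, every $aq_s$ is within $\delta/10$ of the identity.

Put $f_s=bq_s$ and $g=f_1$. The graph of $g$ lies within $\delta$ of $|\mathcal K|$.

The product map $q_s^{\times n}$ carries the orbits in $\mathrm{Fix}(f_s^n)$ into $\mathcal Z_n$, continuously in $s$. Let $\mathcal O$ be a component of $\mathcal Z_n$. By homotopy invariance of the index, $g^n$ has total index zero on the orbits in $(q_1^{\times n})^{-1}(\mathcal O)$.

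This preimage is connected, because $q_1^{\times n}$ is a closed surjection with connected fibres. It lies in $C_n^\delta(g)$. So each $\delta$-class of $g$ is a disjoint union of open and closed subsets of index zero. This holds for all $n$ at once. ∎

**Lemma 5.2.** *If $f$ is $R$-null and is homotopic to $g$ with tracks of length $<\ell$, then $g$ is $(R+\ell)$-null.*

*Proof.* Let $f_s$ be the homotopy. Transport along the tracks maps $C_n^R(f)$ to $C_n^{R+\ell}(g)$. It also maps the sets $\mathrm{Fix}(f_s^n)$ there, continuously in $s$. The total index over each component is zero at $s=0$, and hence at $s=1$. ∎

Homotopic maps are joined by a piecewise geodesic homotopy with tracks of bounded length. So condition (2) of Theorem A is homotopy invariant. In particular, (1) implies (2).

**Proof that (2) implies (1).** We construct maps $g_j\simeq f$ and numbers $\delta_j>0$, with $2\delta_1$ small, such that:

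* $g_j$ is $\delta_j$-null;
* $\Gamma_{11\delta_j}(g_j)$ has no cycles of length at most $j$;
* $\delta_{j+1}\le\delta_j/2$ and $\operatorname{dist}(g_j,g_{j+1})<5\delta_j$.

To start, remove the fixed points of $f$ by Corollary 3.3 with $R=\infty$, and make the result generic. It is still $R$-null for some finite $R$. Apply Proposition 4.1 with $j=1$. Choose $\delta_1$ so that the $12\delta_1$-neighbourhood of $|\mathcal K|$ has no 1-cycles. Proposition 5.1 gives $g_1$.

Given $g_j$, Corollary 3.3 gives a map $g'$ at distance $<\delta_j$ from $g_j$ with no periods $\le j+1$. We may take $g'$ generic. By Lemma 5.2 it is $2\delta_j$-null. Proposition 4.1 gives a path system with
$$|\mathcal K|\subset\Gamma_{4\delta_j}(g')\subset\Gamma_{5\delta_j}(g_j)$$
and with no cycles of length at most $j+1$. Choose $\delta_{j+1}\le\delta_j/2$ so that the $12\delta_{j+1}$-neighbourhood of $|\mathcal K|$ still lies in $\Gamma_{5\delta_j}(g_j)$ and has no such cycles. Proposition 5.1 gives $g_{j+1}$.

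The maps $g_j$ converge uniformly to a map $g\simeq f$, with $\operatorname{dist}(g,g_j)\le10\delta_j$. An orbit of $g$ of period $j$ would be a cycle of $\Gamma_{11\delta_j}(g_j)$. So $g$ has no periodic points. ∎

## 6. The bounded trace

Fix a lift $\tilde f$ to the universal cover, with $\tilde f(gx)=\varphi(g)\tilde f(x)$ for $g\in\pi$. Consider pairs $(P,F)$, where $P$ is a finitely generated projective left $\mathbb Z\pi$-module and $F$ is a $\varphi$-semilinear endomorphism. Let $\widetilde K_0(\mathbb Z\pi;\varphi)$ be their Grothendieck group with respect to exact sequences, modulo the classes $(P,0)$. For cellular $f$, put
$$[f]=\sum_k(-1)^k[C_k(\widetilde M),\tilde f_k].$$
This class is invariant under homotopy and independent of the cell structure [L]. It is the linearization of the class in [CLMPZ].

A *word* is an element $(g_i)_{i\in\mathbb Z/n}$ of $\pi^n$. The *move* by $h\in\pi^n$ is
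$$(g_i)\longmapsto(\varphi(h_i)\,g_i\,h_{i+1}^{-1}).$$
Let $\Sigma\subset\pi$ be symmetric and contain 1. Two words in $\Sigma^n$ are *$\Sigma$-equivalent* if they are connected by moves with $h\in\Sigma^n$, through words in $\Sigma^n$. Let $T_n^\Sigma$ be the free abelian group on the equivalence classes, and put
$$T^b=\operatorname*{colim}_{\Sigma\text{ finite}}\ \prod_{n\ge1}T_n^\Sigma .$$
Vanishing in $T^b$ requires one finite set $\Sigma$ to work for all $n$.

For a square matrix $F$ over $\mathbb Z\pi$, define
$$\mathrm{tr}_n(F)=\sum F_{k_0k_1}\otimes F_{k_1k_2}\otimes\dots\otimes F_{k_{n-1}k_0}\in\mathbb Z[\pi^n].$$
Let $\mathrm{tr}^b(F)\in T^b$ be the class of this sequence.

A semilinear map with matrix $G$ and a linear map with matrix $A$ have composites with matrices $GA$ and $\varphi(A)G$. The monomials in their traces correspond by
$$(g_ia_{i+1})\longmapsto(\varphi(a_i)g_i).$$
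This is the move by $(a_i)$, and only finitely many group elements are involved as $n$ varies. So the two composites have the same bounded trace.

This trace property shows that $\mathrm{tr}^b(P,F)$, defined by extending $F$ by zero to a free module, is independent of choices. It is additive on block triangular matrices and vanishes when $F=0$. It therefore defines a homomorphism
$$\mathrm{tr}^b\colon\widetilde K_0(\mathbb Z\pi;\varphi)\to T^b.$$

### Proof that (2) and (3) are equivalent

Both conditions are homotopy invariant, so we may choose $f$ conveniently. Triangulate $M$, and let $s\colon M'\to M$ be a simplicial approximation to $f$, where $M'$ is a subdivision. Fix $0<\epsilon<1/(m+1)$. Define $\rho\colon M'\to M'$ by replacing the barycentric coordinates $t_v$ by $\max(t_v-\epsilon,0)$ and normalizing. Take $f=s\rho$. It is cellular on $M'$.

A periodic orbit runs through open simplices $\sigma_i$ of $M'$ of a single dimension $k$, with $s$ nondegenerate on $\sigma_i$ and $\sigma_{i+1}\subset s(\sigma_i)$. Conversely, take such a cyclic sequence. The composite of the inverse branches is an affine map from the closed simplex $\sigma_0$ into its interior. So the sequence contains exactly one orbit, and $f^n$ is expanding along $\sigma_0$ there.

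The map $f^n$ sends a neighbourhood of this point into $\sigma_0$. Its index is therefore $(-1)^k$ times the product of the orientation signs.

Choose a lift of each open simplex. This gives lifts $\tilde x$ of all points, lying in a bounded set. Give an orbit the word defined by $\tilde f(\tilde x_i)=g_i\tilde x_{i+1}$. We have shown that
$$\sum_k(-1)^k\mathrm{tr}_n(\tilde f_k)=\sum_{x\in\mathrm{Fix}(f^n)}\mathrm{ind}(f^n,x)\cdot\mathrm{word}(x)\quad\text{in }\mathbb Z[\pi^n].\tag{6.1}$$

Any $n$-chain can be represented by points $y_i\in\widetilde M$ and a word $(g_i)$, using the paths from $\tilde f(y_i)$ to $g_iy_{i+1}$. Replacing $y_i$ by $h_iy_i$ changes the word by the move $h$. We now compare the two equivalence relations, uniformly in $n$.

*Given a finite $R$, there is a finite $\Sigma$ such that orbits in one $R$-class have $\Sigma$-equivalent words.* With $y_i=\tilde x_i$, the words of chains in $C_n^R(f)$ have letters in a finite set depending only on $R$. Subdivide a path of chains so that each point moves by at most 1 on each interval. Consecutive words then differ by moves with letters in a fixed finite set.

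*Given a finite $\Sigma$, there is a finite $R$ such that orbits with $\Sigma$-equivalent words lie in one $R$-class.* Suppose the words of two chains differ by a move $h\in\Sigma^n$, and their points $y_i,y_i'$ lie in our bounded set. Keep the first word and slide each $y_i$ to $h_i^{-1}y_i'$. This joins the two chains, and all points stay in a bounded set depending only on $\Sigma$.

By (6.1), these two statements give the equivalence. This completes the proof of Theorem A. ∎

The same argument applies with $R=\infty$ and $\Sigma=\pi$. It shows that $N(f^n)=0$ exactly when $\mathrm{tr}^b[f]$ maps to zero in $T_n^\pi$.

### Proof of Corollary B

Part (a) is immediate. Part (c) follows from (b), since in the simply connected case $N(f^n)=0$ exactly when $L(f^n)=0$.

In both cases of (b), $\pi$ acts properly and cocompactly by isometries on a proper CAT(0) space $X$. Moreover there is a continuous $\varphi$-equivariant map $\Phi\colon X\to X$ preserving constant-speed geodesics:

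* If $\varphi$ is inner, change the lift so that $\varphi=\mathrm{id}$, and take $\Phi=\mathrm{id}$.
* If $\pi$ is virtually abelian, take $X$ Euclidean. Choose a normal free abelian subgroup $\pi'$ of finite index such that $\pi'$ and $\varphi(\pi')$ act by translations. The affine maps that are equivariant on $\pi'$ form a nonempty affine space. Average over $\pi/\pi'$ to obtain $\Phi$.

It suffices to show that $\pi$-equivalent words $g,g'\in\Sigma^n$ are $\Sigma'$-equivalent, for a finite $\Sigma'$ independent of $n$. They differ by a single move $h\in\pi^n$. Fix $o\in X$, and let $c_i\colon I\to X$ be the geodesic from $o$ to $h_i^{-1}o$. The function
$$t\longmapsto\operatorname{dist}(\Phi c_i(t),\,g_ic_{i+1}(t))$$
is convex. Its end values are $\operatorname{dist}(\Phi o,g_io)$ and $\operatorname{dist}(\Phi o,g_i'o)$. So it is bounded in terms of $\Sigma$ alone.

At finely spaced times $t$, choose $h_i(t)\in\pi$ carrying $c_i(t)$ into a fixed compact set, with $h_i(0)=1$ and $h_i(1)=h_i$. By properness, the words $(\varphi(h_i(t))g_ih_{i+1}(t)^{-1})$ have letters in a fixed finite set. So do the moves between consecutive words. ∎

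## 7. Proof of Theorem C

We construct traces that cancel in each period, but for which bounded cancellation would give an impossibly fast algorithm.

**The group.** For $J\subset\{1,2,\dots\}$ we use a central extension of $\mathbb Z\wr\mathbb Z$ of the kind introduced by P. Hall [Ha]. On $\bigoplus_{i\in\mathbb Z}\mathbb Ze_i$, take the bilinear $\mathbb Z/2$-valued cocycle whose value on $(e_i,e_l)$ is 1 exactly when $i-l\in J$. It is invariant under the shift. Let $G_J$ be the semidirect product of the resulting central extension with the shift.

The group $G_J$ is generated by a lift $a$ of $e_0$, the shift $t$, and a central element $z$ of order 2. We have $G_J/\langle z\rangle=\mathbb Z\wr\mathbb Z$, and for $k\ge1$,
$$[a,t^kat^{-k}]=\begin{cases}z&k\in J,\\1&k\notin J.\end{cases}$$

Choose $J$ recursive but not primitive recursive. Write $a',t',z'$ for the generators of $G_\emptyset=(\mathbb Z\wr\mathbb Z)\times\mathbb Z/2$. Since $\mathbb Z\wr\mathbb Z$ is torsion-free, all elements of $G_J\setminus\{1,z\}$ and $G_\emptyset\setminus\{1,z'\}$ have infinite order.

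Form the multiple HNN extension of $G_J\times G_\emptyset$ that conjugates each of these elements to $t$ and conjugates $z'$ to $z$. It is recursively presented. By Higman's theorem [Hi], every recursively presented countable group embeds in a finitely presented group. Let $\pi$ be a finitely presented group containing this extension.

**The traces.** Take $\varphi=\mathrm{id}$, and put
$$\xi=(1+z)(a+a^{-1}+t+t^{-1}),\qquad\xi'=(1+z')(a'+a'^{-1}+t'+t'^{-1}).$$
Two words of length $n$ are $\pi$-equivalent exactly when their products are conjugate.

Let $b_n$ be the number of words of length $n$ in $a^{\pm1},t^{\pm1}$ that are trivial in $\mathbb Z\wr\mathbb Z$. Of the $8^n$ words in $\mathrm{tr}_n(\xi)$, exactly $2^{n-1}b_n$ have product 1, and as many have product $z$. The rest have products conjugate to $t$. The same counts hold for $\xi'$. Hence
$$\mathrm{tr}_n(\xi)=\mathrm{tr}_n(\xi')\quad\text{in }T_n^\pi\text{ for every }n.\tag{7.1}$$

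Suppose that $\mathrm{tr}^b(\xi)=\mathrm{tr}^b(\xi')$. All coefficients are positive. So there is a finite $\Sigma$ such that, for every $n$, each word of $\mathrm{tr}_n(\xi)$ is $\Sigma$-equivalent to a word of $\mathrm{tr}_n(\xi')$.

Given $k$, spell out $[a,t^kat^{-k}]$ as a word of length $n=4k+4$. Search its $\Sigma$-equivalence class for a word $w'$ of $\mathrm{tr}_n(\xi')$. This is a search in a graph on $|\Sigma|^n$ vertices. Its edges are determined by the fixed finite table of relations $hgh'^{-1}=g'$ among elements of $\Sigma$. The search is therefore primitive recursive.

The product of $w'$ is conjugate to the commutator. So $k\notin J$ exactly when that product is trivial in $(\mathbb Z\wr\mathbb Z)\times\mathbb Z/2$. This test is also primitive recursive, which contradicts the choice of $J$. Thus
$$\mathrm{tr}^b(\xi)\ne\mathrm{tr}^b(\xi').\tag{7.2}$$

**The manifold.** Wedge 2-spheres or 3-spheres onto a presentation complex of $\pi$ to obtain a finite complex $X_0$ with $\chi(X_0)=0$. Put $X=X_0\vee S^2\vee S^3$. Let $h\colon X\to X$ be a cellular map that is the identity on $X_0$ and represents $\xi\cdot[S^2]$ and $\xi'\cdot[S^3]$ on the two spheres.

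For $m\ge7$, embed $X$ in $\mathbb R^m$, and let $M$ be the double of a smooth regular neighbourhood. The inclusion $\iota\colon X\to M$ is an isomorphism on $\pi_1$ and has a retraction $p$. Put $f=\iota hp$. By the trace property,
$$\mathrm{tr}^b[f]=\chi(X_0)\,\mathrm{tr}^b(1)+\mathrm{tr}^b(\xi)-\mathrm{tr}^b(\xi')=\mathrm{tr}^b(\xi)-\mathrm{tr}^b(\xi').$$

By (7.1), $N(f^n)=0$ for every $n$. Hence all the Fuller traces vanish, and so does the class in $\pi_0\mathrm{TR}$ that they determine [MP, §1]. By (7.2) and Theorem A, every map homotopic to $f$ has a periodic point. ∎
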